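# One cork for finitely many smooth structures and exotic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cork theorem of Matveyev and of Curtis–Freedman–Hsiang–Stong confines the difference between two h-cobordant simply connected 4-manifolds to a contractible piece. We show that one contractible piece can account for any finite list of such manifolds and, at the same time, for any finitely generated group of exotic diffeomorphisms of each of them. In particular, every exotic diffeomorphism of a compact simply connected 4-manifold is isotopic to one supported in a compact contractible submanifold. This removes the one-stabilization hypothesis from a theorem of Krushkal–Mukherjee–Powell–Warren and answers their question about the Dehn twist on $K3\#K3$.

## 1. Introduction

Manifolds are smooth and oriented, and corners are rounded. We write $\mathrm{Diff}(X)$ for the group of orientation-preserving diffeomorphisms that are the identity near $\partial X$. Let $\mathcal T(X)\subset\pi_0\mathrm{Diff}(X)$ be the group of classes that are topologically isotopic to the identity rel boundary. Its nontrivial elements are the *exotic diffeomorphisms*. If $X$ is closed and simply connected, $\mathcal T(X)$ consists of all classes acting trivially on $H_2(X)$ [Q, GGHKP].

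A mapping class *localizes* to $K\subset X$ if it has a representative supported in the interior of $K$. A subgroup localizes to $K$ if all its elements do.

### Previous results

Matveyev [M] proved that h-cobordant closed simply connected 4-manifolds decompose as $M\cup W_1$ and $M\cup W_2$. Here $W_1\cong W_2$ is contractible, and the decomposition induces the same isomorphism on $H_2$ as the h-cobordism. Curtis, Freedman, Hsiang and Stong [CFHS] independently proved a decomposition theorem with $M$ simply connected. Kirby [K] gives a combined account. The theorem has since been extended in the following two directions.

* **Several manifolds.** Melvin and Schwartz [MS] proved that any finite list of homeomorphic closed simply connected 4-manifolds arises by regluing one contractible piece by the powers of a periodic boundary diffeomorphism.
* **Diffeomorphisms.** Krushkal, Mukherjee, Powell and Warren [KMPW] proved that finitely many elements of $\mathcal T(X)$ localize to one contractible submanifold, *provided each becomes smoothly trivial after a single connected sum with $S^2\times S^2$*. Shivkumar showed that the complement can be taken simply connected (see [KMPW, §1]).

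Without the one-stabilization hypothesis, [KMPW] localizes a diffeomorphism only to a submanifold homotopy equivalent to a wedge of 2-spheres, and leaves contractibility open. The hypothesis can fail: the Dehn twist on the neck of $K3\#K3$ is exotic [KrM] and survives one stabilization [L]. The introduction of [KMPW] asks whether this twist localizes to a contractible submanifold.

### New results

**Theorem A.** *Let $X_0,\dots,X_{m-1}$ be closed simply connected 4-manifolds. Let $\theta_i:H_2(X_0)\to H_2(X_i)$ be isometries of the intersection forms, with $\theta_0=\mathrm{id}$. Let $\Gamma_i\subset\mathcal T(X_i)$ be arbitrary finitely generated subgroups. Then there are compact 4-manifolds $M$ and $W$ with $\partial M=-\partial W$, a diffeomorphism $h$ of $\partial W$ with $h^m=\mathrm{id}$, and identifications*
$$X_i=M\cup_{h^i}W\qquad(0\le i<m)$$
*such that:*

1. *$M$ is simply connected, $W$ is contractible with handles of index at most 2, and $W\times I\cong D^5$;*
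2. *the inclusions $\iota_i:M\to X_i$ satisfy $\iota_{i*}\iota_{0*}^{-1}=\theta_i$;*
3. *$\Gamma_i$ localizes to $W\subset X_i$ for every $i$.*

With trivial groups $\Gamma_i$, this gives Matveyev's theorem for $m=2$ and the Melvin–Schwartz theorem for general $m$. The new conclusion is (3). It rests on the following theorem, which allows any boundary.

**Theorem B.** *Let $X$ be a compact simply connected 4-manifold. Every finitely generated subgroup of $\mathcal T(X)$ localizes to a compact contractible $C\subset\operatorname{int}X$ with handles of index at most 2 and with $C\times I\cong D^5$. If $X$ is closed, $X\setminus C$ can be taken simply connected.*

**Corollary C.**

1. *The Dehn twist on $K3\#K3$ localizes to a compact contractible submanifold.*
2. *Every compact simply connected $X$ has a contractible open subset in which every element of $\mathcal T(X)$ has a compactly supported representative.*

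The hypotheses of Theorem A cannot be dropped. A class that localizes to $W$ acts trivially on homology. The theorem fails for infinite lists of manifolds by Tange [T], and for infinitely generated $\Gamma_i$ by Konno–Mallick [KoM, Theorem 1.2].

### The idea

A stable isotopy gives two systems of spheres $A_i$ and $S_j$, and two systems $\mathcal V,\mathcal W$ of Whitney discs for their excess intersections. The diffeomorphism localizes near the union of the spheres and discs [Q, KMPW]. For $i\ne j$, the discs of $\mathcal V$ and $\mathcal W$ pair up the same set $A_i\cap S_j$, so together they form 2-cycles. These cycles are the obstacle to contractibility.

We show that $\mathcal V$ is needed only for $i\ge j$, and $\mathcal W$ only for $i\le j$ (Lemma 4.4). In the language of handles, a triangular intersection pattern suffices for cancellation, and the two cancellations can be done in opposite orders. The off-diagonal cycles then never form.

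## 2. Quoted results

**(Q1) Stable isotopy.** Let $X$ be compact and simply connected. Let $f$ represent an element of $\mathcal T(X)$ and be the identity on a ball. Then, for some $n$, the diffeomorphism $f\#\mathrm{id}$ of $X\#n(S^2\times S^2)$ is smoothly isotopic to the identity rel boundary. This combines work of Kreck, Quinn, Saeki, Orson–Powell and Gabai with the correction in [GGHKP]. See [KMPW, Theorem 2.5].

**(Q2) The cork theorem for a pair.** Let $\theta:H_2(X)\to H_2(X')$ be an isometry, with $X,X'$ closed and simply connected. Then there are decompositions $X=M\cup C$ and $X'=M\cup C'$ inducing $\theta$, such that $M$ is simply connected, $C$ and $C'$ have handles of index at most 2, and
$$C\times I\cong C'\times I\cong D^5,\qquad C'\cup_\partial-C\cong S^4.$$
Indeed, $\theta$ is induced by an h-cobordism [Wa, Kr], to which one applies [M, CFHS]. See [K, Theorem and Addenda A–C] and the proof of the Relative Involutory Cork Theorem in [MS].

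**(Q3) Finger and Whitney moves.** We use three standard facts about surfaces in a 4-manifold.

* (a) An isotopy of an embedded surface, transverse at both ends to a fixed embedded surface, can be deformed rel endpoints so that the intersections change only twice: first by disjoint finger moves, then by disjoint Whitney moves. See [Q, §4] and [KMPW, §3.1], and compare the Lemma in [M].
* (b) A finger move is determined up to isotopy by its guiding arc, and homotopic guiding arcs are isotopic [C; FQ, Chapter 1].
* (c) A finger move changes the fundamental group of the complement by adding one relation: the two meridians at the ends of the arc, based using the arc, commute [C].

## 3. Thin submanifolds

This section adapts techniques of [AC, C, St, CFHS, MS]. Throughout, $X$ is compact and simply connected.

A handle decomposition with handles of index at most 2 has an associated 2-complex. Call two such complexes *equivalent* if they are related by the following moves: homotoping the attaching map of a cell in the rest of the complex, and introducing or cancelling a pair of cells of dimensions at most 2.

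**Lemma 3.1** (Andrews–Curtis). *Let $U,U'$ be compact connected oriented 5-manifolds with handles of index at most 2 and with equivalent complexes. If $H^2(U;\mathbb Z/2)=0$, then $U\cong U'$.*

*Proof.* Homotopic links in a 4-manifold are isotopic, so the moves on complexes are realized by handle moves. We may therefore assume that $U$ and $U'$ have the same 1-handlebody and homotopic attaching circles.

Both manifolds are spin. By twisting 1-handles, we can make their spin structures agree on the 1-handlebody. The attaching links are isotopic, and each circle has exactly one framing for which the spin structure extends. So the framed links are isotopic. ∎

**Definitions.** A compact connected 4-manifold $K$ is *thin* if it has handles of index at most 2 and $K\times I\cong\natural^r(S^1\times D^4)$ for some $r\ge0$. A thin $K\subset\operatorname{int}X$ is *admissible* if $\partial X\neq\emptyset$ or $X\setminus K$ is simply connected. We say $K^+$ *extends* $K$ if it is obtained from $K$ by adding collars and handles of index at most 2.

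If $K\subset \operatorname{int}X$ is thin, then $X\setminus K$ is connected and $H_2(X,X\setminus K)\cong H^2(K)=0$. Hence
$$H_1(X\setminus K)=0.\tag{3.1}$$

We also need an observation about plumbing. Suppose a 2-handle is attached to $K$ and is plumbed with the 2-handles of $K$ at $k$ points. Cut its punctured core along arcs from the $k$ punctures to the boundary. This exhibits the union as $K$ together with $k$ 1-handles and one 2-handle. The puncture circles are meridians of attaching circles, so they are trivial in the 1-skeleton. Thus:

**(P)** *The plumbed union extends $K$. Its complex is equivalent to the unplumbed complex with $k$ edges added.*

**Lemma 3.2** (Casson's trick). *Let $L,L'$ be handlebody spines or properly embedded surfaces in a compact 4-manifold $Z$. Suppose they have dimension at most 2, are in general position, and each have simply connected complement. After an isotopy of $L'$ supported in $\operatorname{int}Z$, the group $\pi_1(Z\setminus(L\cup L'))$ is abelian.*

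*Proof.* The group is finitely generated. Since $Z\setminus L'$ is simply connected, it is generated by finitely many conjugates $g_a$ of meridians of $L$. Likewise it is generated by finitely many conjugates $g_b'$ of meridians of $L'$. By (Q3c), finger moves of $L'$ through $L$ impose all the relations $[g_a,g_b']=1$. The resulting quotient is abelian. ∎

**Lemma 3.3.** *Every admissible $K\subset X$ has an admissible contractible extension in $X$.*

*Proof.* Build $X$ from $K$ without 0-handles. Let $K_1$ be $K$ together with all the new 1-handles. Then $K_1$ is thin, so $\pi_1K_1$ has a free basis $x_1,\dots,x_r$.

The *relator* of a remaining 2-handle is the conjugacy class of its attaching circle. The relators of the remaining 2-handles $\gamma_j$ normally generate $\pi_1K_1$, and $\pi_1\partial K_1\to\pi_1K_1$ is onto. Introduce $r$ cancelling 2/3-handle pairs. Slide the new 2-handles $\alpha_k$ over the $\gamma_j$ until $\alpha_k$ has relator $x_k$. After multiplying by $I$, these handles cancel the 1-handles of $K_1\times I\cong\natural^r(S^1\times D^4)$. So $K_1\cup\bigcup\alpha_k$ is thin and contractible. This proves the lemma when $\partial X\neq\emptyset$.

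Now let $X$ be closed. We use Stong's double slides, following [K, §§6–8]. Take a single 4-handle, and let $Y$ be its union with the 3-handles. Choose a free basis $y_1,\dots,y_t$ of $\pi_1Y$. The belt circle of each 2-handle outside $K$ defines its *dual relator* in $\pi_1Y$. The dual relators normally generate $\pi_1Y$, because $X\setminus K_1$ is simply connected.

Introduce $t$ cancelling 1/2-handle pairs, with new generators $z_l$ and 2-handles $\beta_l$. Let $K_2$ be $K_1$ together with these 1-handles. Working upside down, slide $\beta_l$ over the older 2-handles until its dual relator is $y_l$. Right side up, this multiplies the older relators by conjugates of $z_l^{\pm1}$. Put
$$C=K_2\cup\bigcup\alpha_k\cup\bigcup\beta_l .$$
The relator of $\beta_l$ is $z_l$, and that of $\alpha_k$ is $x_k$ modulo the $z_l$. Hence $C\times I\cong D^5$. This remains true after any slides that leave these relators unchanged.

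The complement of $C$ is $Y$ together with the duals of the $\gamma_j$. By (3.1), their dual relators $r_j^*$ generate $H_1(Y)$. After slides among the $\gamma_j$, we may assume that $r_l^*\equiv y_l$ modulo commutators for $l\le t$. It remains to remove the commutators.

Let $\Lambda$ be $\partial K_2$ minus the attaching regions of all the 2-handles. It is also $\partial Y$ minus the dual attaching regions. Then
$$\pi_1\Lambda\longrightarrow\pi_1K_2\times\pi_1Y$$
is onto. Indeed, both projections are onto, and the meridians of the attaching circles die in $\pi_1K_2$ and normally generate $\pi_1Y$.

Let $r_j$ be the relator of $\gamma_j$. Sliding $\beta_l$ over $\gamma_j$ along an arc in $\Lambda$ multiplies the relator of $\beta_l$ by $ur_j^{\pm1}u^{-1}$. It also multiplies $r_j^*$ by $ay_l^{\mp1}a^{-1}$, and changes no other relator or dual relator. By the surjectivity just proved, $u$ and $a$ can be chosen independently.

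Perform two slides with opposite signs and the same $u$. The relator of $\beta_l$ is restored, while $r_j^*$ is multiplied by
$$ay_l^{-1}a^{-1}\cdot by_lb^{-1}$$
with $a,b$ arbitrary. Products of such elements give the whole commutator subgroup. We can therefore arrange that $r_l^*=y_l$ for all $l\le t$. Then $X\setminus C$ is simply connected. ∎

**Lemma 3.4.** *Let $C,C'\subset X$ be admissible and contractible. After an ambient isotopy of $C'$, they have a common admissible contractible extension.*

*Proof.* Put their spines in general position, so that they meet only in finitely many interior points of 2-cells. If $X$ is closed, apply Lemma 3.2 to the spines. Shrink $C$ and $C'$ to small neighbourhoods of their spines. Let $K$ be their union, joined by a 1-handle if they are disjoint.

By (P), $K$ extends both $C$ and $C'$. Its complex is equivalent to that of $(C\times I)\sqcup(C'\times I)\cong D^5\sqcup D^5$ with some 1-handles added. By Lemma 3.1, $K$ is thin. If $X$ is closed, $\pi_1(X\setminus K)$ is abelian, hence trivial by (3.1).

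Apply Lemma 3.3 to $K$. Finally, undo the ambient isotopy that shrank $C$. ∎

Let $\mathcal C\subset\pi_0\mathrm{Diff}(X)$ be the set of classes that localize to some admissible contractible submanifold. A class that localizes to $C$ also localizes to every ambiently isotopic copy of $C$, by conjugation. Lemma 3.4 therefore gives:

**Corollary 3.5.** *The set $\mathcal C$ is a subgroup. It contains every class that localizes to a finite disjoint union of 4-balls. Every finitely generated subgroup of $\mathcal C$ localizes to a single admissible contractible submanifold.*

So Theorem B reduces to the inclusion $\mathcal T(X)\subset\mathcal C$.

## 4. Whitney systems and carriers

Fix $[f]\in\mathcal T(X)$, with $f$ the identity on a ball. By (Q1), $F=f\#\mathrm{id}$ is isotopic to the identity on some
$$N=X\#n(S^2\times S^2).$$
Let $A_i$ and $B_i$ be the two factor spheres in the $i$th summand, and put $A=\bigsqcup A_i$ and $B=\bigsqcup B_i$. Surgery on $A$ turns $N$ back into $X$.

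A *system* is an ordered union $S=\bigsqcup S_i$ of disjoint embedded spheres that is isotopic to $B$ and transverse to $A$. Let $\mathcal D_A\subset\mathrm{Diff}(N)$ be the subgroup preserving each $A_i$ setwise, and let $\mathcal D_A^0$ be its identity component. Define $\mathcal D_B^0$ in the same way.

### The surgery homomorphism

There is a homomorphism
$$\operatorname{sur}:\pi_0\mathcal D_A\to\pi_0\mathrm{Diff}(X)$$
defined as follows. Fix tubular neighbourhoods $S^2\times D^2$ of the $A_i$. Recall that $\mathrm O(3)$ is a deformation retract of the full diffeomorphism group of $S^2$ (Smale), and that $\mathrm{Map}(S^2,\mathrm{GL}_2\mathbb R)\simeq\mathrm O(2)$.

By uniqueness of tubular neighbourhoods, any element of $\mathcal D_A$ can therefore be deformed, in an arbitrarily small neighbourhood of $A$, to act near each $A_i$ by an element of $\mathrm O(3)\times\mathrm O(2)$. The same holds for paths rel endpoints. Such maps extend linearly over the copies of $D^3\times S^1$ glued in by the surgery. This defines $\operatorname{sur}$.

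Clearly $\operatorname{sur}(F)=[f]$. For a compact codimension-zero submanifold $R\subset N$ with $A\subset\operatorname{int}R$, let $R_A\subset X$ be the result of surgery on $A$. The construction gives:

**(S)** *If $g\in\mathcal D_A$ is supported in $\operatorname{int}R$, then $\operatorname{sur}(g)$ localizes to $R_A$.*

### Carriers

A *carrier* for a system $S$ is a diffeomorphism $\Psi\in\mathrm{Diff}(N)$ with $\Psi(A_i)=S_i$ for all $i$. For two carriers of the same system, write
$$\Psi\sim\Psi'\quad\text{if}\quad\operatorname{sur}(\Psi^{-1}\Psi')\in\mathcal C .$$
This is an equivalence relation by Corollary 3.5. Carriers joined by a path of carriers are equivalent. In particular, $r\Psi r^{-1}\sim\Psi$ whenever $r$ is the end of an ambient isotopy preserving $A$ and $S$.

A system $E$ is *dual* to $A$ if $|A_i\cap E_j|=\delta_{ij}$. In that case the sets $A_i\cup E_i$ have disjoint plumbed neighbourhoods $T_i$. Each is a punctured $S^2\times S^2$, which surgery on $A_i$ turns into a 4-ball. Put $T=\bigsqcup T_i$. Then $N\setminus T$ is $X$ with $n$ balls removed, so
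$$\pi_1\bigl(N\setminus(A\cup E)\bigr)=1.\tag{4.1}$$

A *swap* for $E$ is a carrier $\sigma=\sigma_n\cdots\sigma_1$ with $\sigma_i$ supported in $\operatorname{int}T_i$. Swaps exist, however small the $T_i$ are. To construct one, exchange the factors of $S^2\times S^2$, and isotope this map away from $S^2\vee S^2$ to be the identity near the removed ball.

Any two swaps for $E$ are equivalent. After conjugating by an isotopy preserving $A$ and $E$, they are supported in the same $T$. Then (S) and Corollary 3.5 apply, because $T_A$ is a union of disjoint balls.

### Whitney systems

A *Whitney disc of type $(i,j)$* for $S$ is a framed embedded Whitney disc $v$ that pairs two points of $A_i\cap S_j$ and has interior disjoint from $A\cup S$. It has a standard ball neighbourhood $O_v$, which meets $A\cup S$ only in a disc of $A_i$ and a disc of $S_j$.

The Whitney move is an ambient isotopy $\phi_v^t$ supported in $O_v$, starting at the identity and ending at $\phi_v$. The system $\phi_v(S)$ has two fewer intersections with $A$. The inverse $\phi_v^{-1}$ is a finger move on $\phi_v(S)$.

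The ball $O_v$ can be shrunk toward $v$ by an isotopy preserving $A$ and $S$. It can also be shrunk toward the guiding arc of the finger move by an isotopy preserving $A$ and $\phi_v(S)$.

A *Whitney system* $\mathcal V$ for $S$ is a set of such discs, with disjoint balls, such that $\phi_{\mathcal V}(S)$ is dual to $A$. Here $\phi_{\mathcal V}=\prod_{v\in\mathcal V}\phi_v$. It determines a carrier for $S$,
$$\Psi_{\mathcal V}=\phi_{\mathcal V}^{-1}\sigma,\qquad\sigma\text{ a swap for }\phi_{\mathcal V}(S).$$
By the preceding remarks, the equivalence class of $\Psi_{\mathcal V}$ does not depend on $\sigma$. It is also unchanged if $\mathcal V$, with its balls and moves, is transported by an isotopy preserving $A$ and $S$.

**Lemma 4.1.** *There is a system $S$ with Whitney systems $\mathcal V,\mathcal W$ such that, for suitable swaps,*
$$[f]=\operatorname{sur}(\Psi_{\mathcal W}^{-1}\Psi_{\mathcal V}).$$

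*Proof.* Let $F_t$ be an isotopy from the identity to $F$. Apply (Q3a) to the loop of submanifolds $F_t(B)$. While the spheres stay transverse to $A$, their motion is induced by an ambient isotopy preserving $A$. So the deformed loop is induced by an ambient isotopy ending at
$$G=a_2\,\phi_{\mathcal W'}\,a_1\,\phi_{\mathcal V'}^{-1}\,a_0,\qquad a_k\in\mathcal D_A^0,$$
where $\phi_{\mathcal V'}^{-1}$ performs the finger moves and $\phi_{\mathcal W'}$ performs the Whitney moves.

The two loops are homotopic rel endpoints. The parametrized isotopy extension theorem then gives $b=G^{-1}F\in\mathcal D_B^0$. Put $a=a_2a_1a_0$, $\mathcal V=a_0^{-1}\mathcal V'$ and $\mathcal W=(a_1a_0)^{-1}\mathcal W'$. Then
$$F=a\,\phi_{\mathcal W}\,\phi_{\mathcal V}^{-1}\,b .$$
Both $\mathcal V$ and $\mathcal W$ are Whitney systems for $S=\phi_{\mathcal V}^{-1}(B)$, and $\phi_{\mathcal W}(S)=a^{-1}(B)$.

Choose a swap $\sigma$ for $B$ supported in the $S^2\times S^2$ summands, so that it commutes with $F$. Use $a^{-1}\sigma a$ as the swap for $a^{-1}(B)$. Then
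$$\Psi_{\mathcal W}^{-1}\Psi_{\mathcal V}=a^{-1}\sigma^{-1}a\,\phi_{\mathcal W}\phi_{\mathcal V}^{-1}\sigma=a^{-1}\cdot F\cdot(\sigma^{-1}b^{-1}\sigma).$$
The two outer factors lie in $\mathcal D_A^0$, which proves the lemma. ∎

### Diagonal intersections

The next two lemmas are a version of Quinn's arc condition [Q, §4], which is also used in [KMPW]. Similar switches of Whitney discs appear in [GGH].

**Lemma 4.2.** *Let $v\in\mathcal V$ have type $(i,i)$, and let $p$ be the point of $A_i\cap S_i$ left unpaired by $\mathcal V$. There is a Whitney system $\mathcal V'$ with $\Psi_{\mathcal V'}\sim\Psi_{\mathcal V}$, obtained by replacing $v$ with a disc $v'$ that pairs $p$ with one of the two corners of $v$.*

*Proof.* Put $E=\phi_{\mathcal V}(S)$. Then $S$ is obtained from $E$ by finger moves along disjoint arcs. By (4.1) and general position, the arc belonging to $v$ is isotopic to a short arc near $p$, through arcs from $A_i$ to $E_i$ that avoid the other arcs.

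Transport the whole configuration by an ambient isotopy preserving $A$ and $E$, to be undone at the end. Conjugating by it does not affect $\operatorname{sur}$. By (Q3b), we may then assume that $O_v$ lies in a coordinate ball about $p$ which is contained in $\operatorname{int}T_i$ and misses the other balls. In its coordinates $(x,y,z,w)$, we may assume that
$$A_i=\{y=w=0\},\qquad E_i=\{y=x,\ z=0\},\qquad S_i=\{y=g(x,w),\ z=0\}.$$
Here $g(x,0)$ has exactly three zeros $0<x_1<x_2$, all simple. They correspond to $p$ and the two corners of $v$.

In the plane $z=w=0$, take the region between the $x$-axis and the graph of $g(x,0)$ over $[0,x_1]$. This is a standard framed Whitney disc $v'$. Choose $O_{v'}$ inside the coordinate ball.

The new dual system $\phi_{v'}\phi_v^{-1}(E)$ lies in $\operatorname{int}T$, so it has a swap $\sigma'$ supported there. Hence
$$\Psi_{\mathcal V'}^{-1}\Psi_{\mathcal V}=\sigma'^{-1}\phi_{v'}\phi_v^{-1}\sigma$$
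is supported in $\operatorname{int}T$. Its image under $\operatorname{sur}$ lies in $\mathcal C$ by (S). ∎

Let $G_i$ be the graph with vertex set $A_i\cap S_i$ and with one edge for each disc of type $(i,i)$ in $\mathcal V\sqcup\mathcal W$, joining its corners. A double edge counts as a cycle.

**Lemma 4.3.** *We can change $\mathcal V$, without changing the class of $\Psi_{\mathcal V}$, so that no $G_i$ has a cycle.*

*Proof.* Each vertex meets at most one edge from each Whitney system, so each component of $G_i$ is a path or a cycle. The vertex $p$ left unpaired by $\mathcal V$ is an end of a path. Any cycle contains an edge $v\in\mathcal V$. Applying Lemma 4.2 to $v$ opens that cycle and joins it to the path. This lowers the number of cycles by one, and we repeat. ∎

### Off-diagonal intersections

Let $\mathcal V^{\ge}$ be the set of discs of $\mathcal V$ of type $(i,j)$ with $i\ge j$. Define $\mathcal V^{\le}$ similarly. The following lemma is the main new step.

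**Lemma 4.4** (Triangular lemma). *Let $\Omega$ be any open neighbourhood of the union of $A$, $S$ and the discs of $\mathcal V^{\ge}$. Then $\Psi_{\mathcal V}$ is equivalent to a carrier supported in $\Omega$. The same holds with $\mathcal V^{\le}$ in place of $\mathcal V^{\ge}$.*

*Proof.* Shrink the balls so that $O_v\subset\Omega$ for all $v\in\mathcal V^\ge$. Put $E=\phi_{\mathcal V}(S)$ and
$$\psi=\prod_{v\in\mathcal V^\ge}\phi_v,\qquad \lambda_j^t=\prod_{i<j}\ \prod_{v\text{ of type }(i,j)}\phi_v^t,\qquad\lambda_j=\lambda_j^1 .$$
The maps $\psi,\lambda_1,\dots,\lambda_n$ have disjoint supports, and their product is $\phi_{\mathcal V}$. The map $\psi$ is supported in $\Omega$. From the types of the discs we get:

**(∗)** The balls supporting $\lambda_j^t$ miss $A_k$ for $k\ge j$, and miss $S_k$ and $E_k$ for $k\ne j$.

It follows that
$$\lambda_j^{-1}(A_j\cup E_j)=A_j\cup\psi(S_j)\subset\Omega .$$
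We can therefore choose the neighbourhoods $T_j$ of $A_j\cup E_j$ so small that:

* (i) $\lambda_j^{-1}(T_j)\subset\Omega$;
* (ii) for $k>j$, the set $T_k$ misses the balls supporting $\lambda_j$.

Choose a swap $\sigma_n\cdots\sigma_1$ for $E$ supported in these neighbourhoods. For $0\le t\le1$, define
$$\Psi^t=\phi_{\mathcal V}^{-1}\,(\sigma_n\lambda_n^t)\cdots(\sigma_2\lambda_2^t)(\sigma_1\lambda_1^t).$$

We claim that every $\Psi^t$ is a carrier for $S$. Follow $A_k$ through the factors from right to left, using (∗).

* The factors with $j<k$ fix $A_k$ pointwise, and so does $\lambda_k^t$.
* The map $\sigma_k$ takes $A_k$ to $E_k$.
* The factors with $j>k$ fix $E_k$ pointwise.
* The map $\phi_{\mathcal V}^{-1}$ takes $E_k$ to $S_k$.

This proves the claim. Hence $\Psi_{\mathcal V}=\Psi^0\sim\Psi^1$.

By (ii), $\lambda_j^{-1}$ commutes with $\sigma_k\lambda_k$ for $k>j$. Distributing the factors of $\phi_{\mathcal V}^{-1}$ gives
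$$\Psi^1=\psi^{-1}\,(\lambda_n^{-1}\sigma_n\lambda_n)\cdots(\lambda_1^{-1}\sigma_1\lambda_1).$$
The $j$th bracket is supported in $\lambda_j^{-1}(T_j)$, which lies in $\Omega$ by (i). So $\Psi^1$ is supported in $\Omega$.

The definition of $\Psi_{\mathcal V}$ does not depend on the order of the indices, because the $\sigma_j$ commute. Reversing that order proves the statement for $\mathcal V^\le$. ∎

## 5. Proof of Theorem B

Take $S,\mathcal V,\mathcal W$ from Lemma 4.1, and modify $\mathcal V$ by Lemma 4.3. To show that $[f]\in\mathcal C$, it suffices to show that $\Psi_{\mathcal V}\sim\Psi_{\mathcal W}$.

### Step 1. The support

Choose a plumbed neighbourhood $P$ of $A\cup S$ so small that each Whitney disc meets it in a boundary collar. Put $Z=N\setminus\operatorname{int}P$. The truncated discs are properly embedded in $Z$.

Perturb $\mathcal W$ by an isotopy that preserves $P$ and is fixed near $A\cup S$. We can arrange that the truncated discs of $\mathcal V$ and $\mathcal W$ have disjoint boundaries and meet transversely.

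The complement in $Z$ of the discs of $\mathcal V$ is homotopy equivalent to
$$N\setminus\Bigl(A\cup S\cup\bigcup_{v\in\mathcal V} O_v\Bigr)=N\setminus\Bigl(A\cup\phi_{\mathcal V}(S)\cup\bigcup_{v\in\mathcal V} O_v\Bigr).$$
On the right, the balls are neighbourhoods of arcs. So this space is simply connected by (4.1). Putting some discs back does not create fundamental group, so the complement of $\mathcal V^\ge$ in $Z$ is simply connected. The same holds for $\mathcal W^\le$.

By Lemma 3.2, after an ambient isotopy of $\mathcal W$ supported in $\operatorname{int}Z$, the complement of $\mathcal V^\ge\cup\mathcal W^\le$ in $Z$ has abelian fundamental group. These isotopies change neither the class of $\Psi_{\mathcal W}$ nor the graphs $G_i$.

Let $R$ be the union of $P$ and small tubular neighbourhoods of the truncated discs of $\mathcal V^\ge$ and $\mathcal W^\le$. If $R$ is disconnected, join its components by 1-handles. Then $X\setminus R_A=N\setminus R$ has abelian fundamental group.

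### Step 2. The manifold $R_A$ is thin

Each truncated disc contributes a 2-handle attached to $P_A$, and each intersection between discs is a plumbing. By (P), the plumbings only add edges to the complex. So do the connecting 1-handles. We ignore these edges and describe the rest of the complex.

The surgered neighbourhood $D^3\times S^1$ of $A_i$ gives a vertex $a_i$ and a loop $\mu_i$, the meridian of $A_i$.

The part of $S_j$ outside the neighbourhood of $A$ is a planar surface, with one boundary circle for each $p\in A\cap S_j$. Choose a vertex $s_j$ in it. Choose arcs $e_p$ from $s_j$ to these circles, disjoint except at $s_j$. For $p\in A_i$, write $i(p)=i$ and regard $e_p$ as an edge from $s_j$ to $a_i$.

The boundary arcs of the discs of $\mathcal V$ on $S_j$ are disjoint. We can therefore choose the $e_p$ so that, whenever $\mathcal V$ pairs $p$ with $q$, the arcs $e_p,e_q$ are adjacent at $s_j$ and their union is parallel to that boundary arc. To do this, run disjoint arcs from $s_j$ to the boundary arcs, and split each in two.

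There are three kinds of 2-cells.

1. The rest of $S_j$ is a cell $c_j$ attached along
$$\prod_{p\in A\cap S_j}e_p\,\mu_{i(p)}^{\epsilon(p)}\,e_p^{-1}.$$
Here $\epsilon(p)$ is the sign of $p$, and the factors appear in the cyclic order of the arcs at $s_j$.
2. A disc of $\mathcal V^\ge$ with corners $p,q\in A_i\cap S_j$ gives a cell attached along $e_p\mu_i^ke_q^{-1}$, for some integer $k$.
3. A disc of $\mathcal W^\le$ with corners $p,q\in A_i\cap S_j$ gives a cell attached along $e_p\mu_i^ke_q^{-1}\omega$, for some integer $k$. Here $\omega$ is a loop in the planar surface, hence a product of conjugates of the $\mu_l^{\pm1}$.

A pair $p,q$ from (2) contributes the subword
$$e_p\mu_i^{\pm1}e_p^{-1}\,e_q\mu_i^{\mp1}e_q^{-1}$$
to the boundary of $c_j$. The relation $e_q=e_p\mu_i^k$ makes this subword trivial, so sliding $c_j$ over the cell in (2) deletes it.

After all these deletions, the word of $c_j$ consists of one conjugate of $\mu_j^{\pm1}$ and some conjugates of $\mu_i^{\pm1}$ with $i<j$. By induction on $j$, we can slide $c_j$ over $c_1,\dots,c_{j-1}$ until it is attached along $\mu_j^{\pm1}$. Use these cells to delete every $\mu_i$ from the words in (2) and (3). Then cancel each $c_j$ against $\mu_j$.

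What remains is the graph with edges $e_p$, together with one bigon $e_pe_q^{-1}$ for each disc of $\mathcal V^\ge\sqcup\mathcal W^\le$.

Consider the auxiliary graph with vertex set $A\cap S$ and with these discs as edges. On $A_i\cap S_i$ it is $G_i$, which has no cycle. On $A_i\cap S_j$ with $i\ne j$ it is a matching, because only one of the two Whitney systems contributes there. So the auxiliary graph is a forest.

A leaf $p$ of this forest corresponds to an edge $e_p$ lying in exactly one bigon. Cancel that edge against that bigon, and repeat. This removes all the 2-cells. The complex of $R_A$ is thus equivalent to a graph, and $R_A$ is thin by Lemma 3.1.

### Step 3. Conclusion

By Step 1 and (3.1), $X\setminus R_A$ is simply connected. So $R_A$ is admissible. By Lemma 3.3 it lies in an admissible contractible submanifold.

Apply Lemma 4.4 with $\Omega=\operatorname{int}R$, once to $\mathcal V^\ge$ and once to $\mathcal W^\le$. We obtain carriers $\Psi'\sim\Psi_{\mathcal V}$ and $\Psi''\sim\Psi_{\mathcal W}$, both supported in $\operatorname{int}R$. By (S), $\operatorname{sur}(\Psi''^{-1}\Psi')$ localizes to $R_A$, and so lies in $\mathcal C$. Therefore
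$$\Psi_{\mathcal V}\sim\Psi'\sim\Psi''\sim\Psi_{\mathcal W}.$$
This proves that $\mathcal T(X)\subset\mathcal C$. Theorem B follows from Corollary 3.5. ∎

**Proof of Corollary C.** The Dehn twist acts trivially on homology, so (1) follows from Theorem B.

For (2), enumerate the countable group $\mathcal T(X)$ as $f_1,f_2,\dots$. Theorem B and Lemma 3.4 give admissible contractible submanifolds $C_k\subset\operatorname{int}C_{k+1}$ such that $f_k$ localizes to $C_k$. Their union is an open manifold with trivial homotopy groups, so it is contractible. ∎

## 6. Proof of Theorem A

A *common decomposition* of $X_0,\dots,X_k$ is a family of decompositions $X_i=M\cup_\Sigma C_i$ inducing the $\theta_i$, such that $M$ is simply connected, each $C_i$ is thin and contractible, and
$$C_i\cup_\Sigma-C_0\cong S^4\quad\text{for all }i.$$

**Lemma 6.1.** *Given a common decomposition, suppose that for some $j$ the submanifold $C_j\cup_\Sigma Q\subset X_j$ is an admissible contractible extension of $C_j$. Then*
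$$X_i=\overline{M\setminus Q}\ \cup\ (C_i\cup_\Sigma Q)$$
*is again a common decomposition.*

*Proof.* The cobordism $Q$ is built on $\Sigma$ with handles of index at most 2. So each $C_i\cup Q$ has handles of index at most 2.

For each $i$, consider two 5-balls with $\Sigma\times I$ in their boundaries. The first is $C_i\times I$. The second is a standard ball bounded by $C_i\cup(\Sigma\times I)\cup-C_0\cong S^4$. Attach $Q\times I$ to either ball along $\Sigma\times I$.

In every case we obtain a 5-dimensional handlebody whose complex is the relative complex of $(Q,\Sigma)$, with $\Sigma$ collapsed to a vertex. One of these handlebodies is $(C_j\cup Q)\times I\cong D^5$. By Lemma 3.1, all of them are 5-balls.

The first kind shows that $C_i\cup Q$ is thin and contractible. The boundary of the second kind shows that $(C_i\cup Q)\cup-(C_0\cup Q)\cong S^4$. The new complement is simply connected by admissibility. Its inclusions into the $X_i$ are isomorphisms on $H_2$ and factor through $M$, so they induce the same $\theta_i$. ∎

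**Including all the manifolds.** Start with a ball in $X_0$. Suppose that $X_0,\dots,X_{k-1}$ have a common decomposition, with piece $C_0\subset X_0$. By (Q2), the pair $X_0,X_k$ also has one, with piece $C\subset X_0$.

By Lemma 3.4, after an isotopy of $C$, the pieces $C_0$ and $C$ have a common admissible contractible extension $C^+$. Apply Lemma 6.1 to both decompositions. They now share the piece $C^+$ and its complement, so together they form a common decomposition of $X_0,\dots,X_k$. By induction we obtain one for all $m$ manifolds.

**Including the diffeomorphisms.** By Theorem B, $\Gamma_j$ localizes to an admissible contractible submanifold of $X_j$. By Lemma 3.4, it therefore localizes to an admissible contractible extension of $C_j$. Apply Lemma 6.1, and do this for each $j$ in turn. The pieces only grow during this process. We end with a common decomposition $X_i=M_0\cup_\Sigma C_i$ in which $\Gamma_i$ localizes to $C_i$ for every $i$.

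**Making the pieces equal.** We use Matveyev's boundary sum trick, in the cyclic form given in [MS]. Choose a rotation $\rho$ of $D^4$ of order $m$, disjoint 3-balls $\delta_k=\rho^k(\delta_0)\subset\partial D^4$ for $0\le k<m$, and a 3-ball $\delta\subset\Sigma$.

Attach $C_k$ to $D^4$ by identifying $\delta$ with $\delta_k$, compatibly with $\rho$. This gives a thin contractible manifold
$$W=C_0\natural\cdots\natural C_{m-1}.$$
Its boundary is a connected sum of $m$ copies of $\Sigma$. The rotation induces a diffeomorphism $h$ of $\partial W$ that permutes these copies cyclically and satisfies $h^m=\mathrm{id}$.

Construct $M$ in the same way from $-D^4$, with $M_0$ in position $0$ and a copy of $-C_0$ in each other position. Then $M$ is simply connected and $\partial M=-\partial W$.

Gluing by $h^i$ matches $M_0$ with $C_i$, and matches each copy of $-C_0$ with some $C_k$. The two central balls form a standard $S^4$. Hence
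$$M\cup_{h^i}W\ \cong\ (M_0\cup C_i)\ \#\ \mathop{\#}_{k\ne i}(-C_0\cup C_k)\ \cong\ X_i .$$
All the additional summands are standard spheres. So this identification can be taken to be the identity outside an arbitrarily small ball about $\delta$ in $X_i$. In particular, the inclusions of $M$ induce the $\theta_i$.

Choose representatives of finitely many generators of $\Gamma_i$ supported in $\operatorname{int}C_i$, and choose that small ball to miss their supports. These representatives are then supported in $\operatorname{int}W$. Hence $\Gamma_i$ localizes to $W$, and Theorem A is proved. ∎
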